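\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Herm}{Herm}
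\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\df}{def}

\begin{document}
\title[Characteristic polynomials of random graphs]{Characteristic Polynomials of Random Graphs: Universality with Pairings and Galois Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the characteristic polynomial of the Erd\H{o}s--R\'enyi graph $G(n,q)$ is irreducible with Galois group $S_n$, with probability tending to $1$. The same holds for random integer matrices, symmetric or not, with any fixed nonconstant entry distribution. For the graph Laplacian, after the trivial root is removed, the group is $S_{n-1}$. This settles the irreducibility conjecture of Babai and of Vu and Wood, which for sign matrices had been proved under the extended Riemann hypothesis. We deduce it from a universality theorem for the whole cokernel of $x-M$, as a module over $(\Z/m\Z)[x]$ with its pairing: modulo an odd integer $m$, the conjugacy class of $M$ is close in total variation to that of a uniform matrix with the same values of $\tr M$ and $\tr M^2$. The proof rests on an entropy inequality that compares a column of the matrix with a coordinate vector.
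\end{abstract}
\maketitle

\section{Introduction}

A symmetric integer matrix $M$ has a cokernel, whose torsion subgroup carries a canonical duality pairing. For the Laplacian of a connected graph this torsion subgroup is the sandpile group. Clancy, Leake, and Payne \cite{CLP} predicted how the group and its pairing are distributed when the graph is random. Wood \cite{Wood} proved the prediction for the Sylow subgroups, and Hodges \cite{Hodges} proved it for the Sylow subgroups with their pairings. Both results are instances of one principle: arithmetic invariants should not be able to tell a random $0/1$ matrix from a uniform matrix modulo $m$.

The cokernel of $M$ is the fiber at $x=0$ of a much larger object, the $\Z[x]$-module $\Z[x]^n/(x-M)\Z[x]^n$ with the pairing $u^t(x-M)^{-1}v$. The part of the order of the group is now played by the characteristic polynomial. We show that the principle holds for the whole of this module modulo any odd $m$. As a result we can determine the Galois group of the characteristic polynomial.

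Let $\xi$ be a nonconstant random integer. We consider three models for an $n\times n$ matrix $M_n$.
\begin{enumerate}
\item[(I)] The off-diagonal entries are independent copies of $\xi$.
\item[(II)] $M_n$ is symmetric, and the entries above the diagonal are independent copies of $\xi$.
\item[(III)] $M_n$ is the Laplacian of $G(n,q)$, that is, the adjacency matrix minus the diagonal matrix of degrees. Here $\xi$ is Bernoulli with mean $q\in(0,1)$.
\end{enumerate}
In (I) and (II) the diagonal entries are independent and identically distributed, and independent of the other entries. Their law is arbitrary and may be constant. Thus (II) includes the adjacency matrix of $G(n,q)$.

\begin{theorem}\label{thm:galois}
Fix $\xi$, and let $n\to\infty$. In models \textup{(I)} and \textup{(II)}, with probability tending to $1$, the polynomial $\det(x-M_n)$ is irreducible over $\Q$ and has Galois group $S_n$. In model \textup{(III)}, with probability tending to $1$, the polynomial $\det(x-M_n)/x$ is irreducible and has Galois group $S_{n-1}$.
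\end{theorem}

Two invariants of $M_n$ plainly remember its entries. An adjacency matrix has trace $0$, and a symmetric sign matrix has $\tr M_n^2=n^2$. Our universality theorem says that nothing else is remembered.

To state it, define a random matrix $U_n$ over $\Z/m\Z$ in two steps. First sample $(\tr U_n,\tr U_n^2)$ from the law of $(\tr M_n,\tr M_n^2)$ modulo $m$. Then choose $U_n$ uniformly subject to these values: among all matrices in model (I), among symmetric matrices in model (II), and among symmetric matrices with zero row sums in model (III).

\begin{theorem}\label{thm:univ}
There is an absolute constant $C$ with the following property. Let $m\geq3$ be odd and let $K\geq m$. Suppose that $\xi$ is nonconstant modulo every prime dividing $m$, and that every value taken by $\xi$ modulo $m$ has probability at least $1/K$. Then $M_n$ and $U_n$ can be coupled so that, with probability at least
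\[1-K^Cn^{-1/400},\]
we have $M_n\equiv gU_ng^{-1}\pmod m$ for some $g\in\GL_n(\Z/m\Z)$. In models \textup{(II)} and \textup{(III)} we may also require $g^tg=1$.
\end{theorem}

The oddness of $m$ cannot be dropped from this statement, since an adjacency matrix is alternating modulo $2$.

\subsection{Cokernels and their pairings}
Two symmetric matrices over $\Z/m\Z$ are orthogonally conjugate exactly when their $(\Z/m\Z)[x]$-modules are isomorphic with their pairings. So Theorem~\ref{thm:univ} applies jointly to the cokernels modulo $m$ of all polynomials in $M_n$, of every degree. It also applies to the complete factorization of the characteristic polynomial modulo each prime dividing $m$.

The universality theorems of Wood and Hodges concern the fiber at $x=0$. So do the quantitative version of Hodges's theorem due to Shen \cite{Shen} and the work of Nguyen and Wood \cite{NW} on cyclicity. For nonsymmetric matrices, universality for factors of bounded degree is studied by Luh, Meehan, and Nguyen \cite{LMN} and by Cheong and Yu \cite{CY}. Lvov and Van Werde \cite{LVW} study the $\Z[x]$-modules of uniformly distributed symmetric matrices as a model for graphs. The new feature of Theorem~\ref{thm:univ} is that it reaches the factors whose degree is proportional to $n$. Unlike \cite{Wood,Hodges}, we need the entries to be identically distributed.

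\subsection{The irreducibility conjecture}
Babai, in the 1970s, and Vu and P.~M.~Wood, in 2009, conjectured that the characteristic polynomial of a random discrete matrix is irreducible with high probability; see \cite{Eb} for the history. Assuming the extended Riemann hypothesis, Eberhard \cite{Eb} proved this for matrices with independent entries drawn from a finitely supported law, and he showed that the Galois group contains $A_n$. His result is unconditional when the entries are uniform modulo a product of four distinct primes. Ferber, Jain, Sah, and Sawhney \cite{FJSS} proved irreducibility for symmetric sign matrices, again under the extended Riemann hypothesis. Theorem~\ref{thm:galois} assumes no unproved hypothesis, and it also rules out $A_n$.

We pass from Theorem~\ref{thm:univ} to Theorem~\ref{thm:galois} by comparing factorizations modulo several primes. This follows Bary-Soroker and Kozma \cite{BK} and Eberhard, and it uses a theorem of \L uczak and Pyber \cite{LP}. The obstacle to that strategy is that the reductions of a $0/1$ matrix modulo different primes determine one another. Theorem~\ref{thm:univ} shows that, given the two traces, their conjugacy classes are nevertheless asymptotically independent.

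\subsection{Our methods}
Take a $b\times b$ principal block $A$ of the matrix and $\ell$ further columns, and forget the coordinates by applying a random isometry. Let $D(b,\ell)$ be the amount by which the entropy of the result falls short of its value for a uniform matrix. We compare two ways of adjoining one more vector: a new column $x$, or a coordinate vector $e_a$. Three observations drive the proof.
\begin{enumerate}
\item Adjoining $e_a$ is the same as removing the vertex $a$ from the block and keeping its column. This leads from $D(b,\ell)$ to $D(b-1,\ell+1)$.
\item Exchanging two entries of row $a$ adds a multiple of $e_a$ to one column and subtracts it from another. So a column $x_1$, even when $x_1+x_2$ is known, is at least as random as a coordinate vector.
\item The sum of $k$ columns is uniform when $k$ is moderately large.
\end{enumerate}
By (2) and (3), $k$ columns lose no more entropy than $k-1$ coordinate vectors. With (1), the gap between $k$ and $k-1$ gives a recursion which keeps $D(b,\ell)$ bounded as $b\to\infty$. It follows that a single new column looks uniform, and a short Fourier argument finishes the comparison.

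Several ingredients are borrowed. The handling of sums and conditional entropies is in the spirit of the entropy sumset calculus of Ruzsa and Tao \cite{Tao}. Conditioning on many exchangeable samples to weaken dependence goes back to the pinning lemmas of \cite{Mon,RT}. The passage from a norm inequality to an entropy inequality in Lemma~\ref{lem:super} is a standard duality; see \cite{CC}.

\subsection{Outline of the paper}
Section~\ref{sec:back} sets up a common language for models (I) and (II). Sections~\ref{sec:I}--\ref{sec:III} prove that $D(b,\ell)$ is bounded. Section~\ref{sec:compare} deduces Theorem~\ref{thm:univ} for these two models, and Section~\ref{sec:lap} treats the Laplacian. Theorem~\ref{thm:galois} is proved in Section~\ref{sec:galois}.

\section{Background}\label{sec:back}

\subsection{Hermitian matrices}
Put $R=\Z/m\Z$. In models (II) and (III), let $\A=R$ with the trivial involution. In model (I), let $\A=R\times R$ with the involution $y\mapsto\bar y$ that exchanges the factors, and identify a matrix $M$ with $(M,M^t)$. In each case our matrices are Hermitian over $\A$. We write $Z^*$ for the conjugate transpose and $\Herm_b$ for the group of $b\times b$ Hermitian matrices.

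From now on $\xi$ denotes an off-diagonal entry viewed in $\A$. In model (I) it is a pair of independent copies of the original variable. Its law is invariant under the involution, its atoms have probability at least $K^{-2}$, and the differences of its atoms generate the additive group of $\A$.

Let $\Tr y=y+\bar y\in R$ and $e(y)=\exp(2\pi iy/m)$. As $m$ is odd, the pairing $\Tr(yy')$ on $\A$ is perfect, and the characters of $\Herm_b$ are $A\mapsto e(\tr\Theta A)$ with $\Theta\in\Herm_b$. Every residue field of $\A$ is some $\F_p$ with $p\geq3$. A nontrivial homogeneous linear equation over $\A$ implies a nontrivial one over some residue field, as one sees by multiplying it by a suitable scalar.

Vectors in $\A^b$ are \emph{independent} if they are linearly independent modulo every maximal ideal $\mm$. Witt's extension theorem (see \cite{First} for rings such as $\A$) says that the unitary group $\{g:g^*g=1\}$ acts transitively on the independent tuples $Z$ with a given matrix $Z^*Z$. In model (I) this group is $\GL_b(R)$, acting on matrices by conjugation. Let $\one$ be the all-ones vector, and let $O_b$ be the group of unitary $b\times b$ matrices that fix $\one$. For $I\subset[b]$ we write $e_I$ for the tuple of coordinate vectors $(e_a)_{a\in I}$.

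\subsection{Gram statistics}
Let $A\in\Herm_b$, and let $Z=(z_1,\dots,z_\ell)$ be a tuple of column vectors. Put $Z_+=(\one,z_1,\dots,z_\ell)$ and
\[s(A,Z)=\big(\tr A,\ \tr A^2,\ Z_+^*Z_+,\ Z_+^*AZ_+,\ Z_+^*A^2Z_+\big).\]
We omit the constant entry $\one^*\one$, and regard $s(A,Z)$ as an element of a finite abelian group $\calS_\ell$. We single out the entries
\[\sigma(A)=(\tr A,\ \tr A^2,\ \one^*A\one),\qquad s^0(A,Z)=\big(\sigma(A),\ (z_i^*z_i,\ \one^*z_i)_{i\leq\ell}\big).\]

Call $A$ \emph{regular} if, over every residue field, $P(A)$ has rank at least $b/3$ for every nonzero polynomial $P$ of degree at most $2$. Call $(A,Z)$ \emph{generic} if $A$ is regular and the $3(\ell+1)$ columns of $Z_+$, $AZ_+$ and $A^2Z_+$ are independent. Genericity is preserved by invertible linear changes of $Z$ and by passing to subtuples.

\subsection{Notation}
We always assume $b\geq K^{C_0}$ for a large absolute constant $C_0$. This is harmless, since Theorem~\ref{thm:univ} is trivial when $n\leq K^{O(1)}$. The tuples in our lemmas have length $O(b^{1/10})$, so that $|\calS_\ell|\leq\exp(b^{1/4})$.

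A quantity is \emph{negligible}, written $\negl$, if it is $O(\exp(-b^c))$ with absolute constants. An event happens \emph{often} if its probability is at least $K^{-O(1)}$. We write $H$ for Shannon entropy. Distances between laws are in total variation, and they are averaged over any conditioning. Our random variables take at most $\exp(O(b^3))$ values, so a negligible change of law changes entropies negligibly.

We use Odlyzko's lemma \cite{Odl} in the following form. If a random vector over a field has independent entries, none of which takes a value with probability more than $1-\alpha$, then it lies in a given subspace of codimension $j$ with probability at most $(1-\alpha)^j$.

\section{Obtaining the entropy bound I: Character sums}\label{sec:I}

\begin{lemma}\label{lem:gauss}
Let $A$ be regular, let $Y$ be a fixed independent tuple, and let $Z$ be a uniformly random tuple. Then the Hermitian matrices $Z^*A^jZ$ $(j=0,1,2)$ and the matrix $Y^*Z$ are jointly uniform, with negligible relative error at each value. In particular, if $(A,Z_0)$ is generic, then the entries of $s(A,Z_0,Z)$ that involve $Z$ are uniform in this sense.
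\end{lemma}

\begin{proof}
If $P$ is a nonzero polynomial over $\A$ of degree at most $2$, then $P(A)z=0$ for at most a fraction $3^{-b/3}$ of all $z$. Consider a nontrivial character of the listed entries. If it involves some $Z^*A^jZ$, then differencing once bounds its squared mean by this fraction. Otherwise it is a nontrivial linear character of $Z$, and its mean is $0$. There are at most $\exp(b^{1/4})$ characters, so Fourier inversion finishes the proof.
\end{proof}

Until the end of Section~\ref{sec:compare}, $A$ is a $b\times b$ matrix from model (I) or (II), and $X=(x_1,\dots,x_\ell)$ has independent entries with law $\xi$, independent of $A$. Put
\[k=\lfloor b^{1/100}\rfloor,\qquad h=5k^2,\qquad\eps=b^{-1/2}.\]
When $\ell\geq k$, put $z=x_1+\dots+x_k$ and $Y=(x_{k+1},\dots,x_\ell)$.

\begin{lemma}\label{lem:char}
Let $\chi$ be a character of $\calS_\ell$, evaluated at $s(A,X)$.
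\begin{enumerate}
\item If $\chi$ involves an entry outside $s^0(A,X)$, then $|\E\chi|\leq e^{-\sqrt b}$.
\item Either $\chi$ is almost surely a function of $s(A,Y,z)$, or $\E\big|\E(\chi\mid A,Y,z)\big|\leq e^{-\sqrt b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\chi=e\big(\alpha\tr A+\theta\tr A^2+\sum_{j=0}^2\tr(A^jW_j)\big)$, where $W_j=X_+\Theta_jX_+^*$ and the $\Theta_j$ are Hermitian matrices indexed by $0,\dots,\ell$. Let $r_a$ be row $a$ of $X_+$. Because the differences of atoms generate $\A$, a nonconstant affine function of $r_a$ often avoids any given value, and a nonzero linear function of $r_a$ is often nonzero.

Choose $\lfloor b/3\rfloor$ disjoint triples of vertices $(a,c,a')$. Condition on $W_0,W_1,W_2$ and on all entries of $A$ other than the $A_{ac}$ and $A_{ca'}$. The phase is then a sum of independent terms, one for each triple. The term of a triple is nonconstant in each of the following cases.
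\begin{itemize}
\item $(W_2)_{a'a}\neq0$. Indeed, its mixed differences are $\Tr(dd'(W_2)_{a'a})$, where $d$ and $d'$ range over the differences of atoms.
\item $W_2=0$, and $(W_1)_{ca}$ avoids one exceptional value depending on $\theta$, which is $0$ if $\theta=0$. Indeed, $\Tr(\xi w)+2\theta\xi\bar\xi$ is constant for at most one $w$.
\end{itemize}
A nonconstant term contributes a factor of modulus at most $1-K^{-O(1)}$. So if the triples fall into one of these cases independently and often, the mean is at most $\exp(-b/K^{O(1)})$ in modulus.

(1) We have $(W_j)_{a'a}=r_{a'}\Theta_jr_a^*$. If $\Theta_2\neq0$, the first case happens often. If $\Theta_2=0$ and $\Theta_1$ has a nonzero entry outside position $(0,0)$, the second happens often. Otherwise $\Theta_0$ has a nonzero entry $(i,j)$ with $1\leq i<j$. Then the phase is a function of $A$ plus a sum of independent row terms, and each row term has a nonzero mixed difference in its entries $i$ and $j$. This gives the same bound.

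(2) Suppose first that $\Theta_1u\neq0$ or $\Theta_2u\neq0$, where $u=e_i-e_{i'}$ and $1\leq i<i'\leq k$. Take the largest $j$ with $\Theta_ju\ne0$. Form $X'$ by exchanging the entries $i$ and $i'$ in a uniformly random set of rows, so that $X_+'=X_++wu^*$ for a column vector $w$. Conditioning on the unordered pairs of entries and using Cauchy--Schwarz, we get
\[\big(\E|\E(\chi\mid A,Y,z)|\big)^2\leq\E\,\chi(A,X)\overline{\chi(A,X')}.\]
The phase on the right has the form above, with $\alpha=\theta=0$ and with each $W_\nu$ replaced by $X_+\Theta_\nu X_+^*-X_+'\Theta_\nu X_+'^*$. If $j=1$, the new $W_2$ is zero. If row $a'$ is not exchanged, the $(a',a)$ entry of the new $W_j$ is $-r_{a'}\Theta_ju\,\bar w_a$. This is often nonzero, so the bound follows.

We may now assume that $\Theta_1$ and $\Theta_2$ kill all such $u$. Their contributions are then functions of $s(A,Y,z)$. It remains to treat $\sum_ar_a\Theta_0r_a^*$. The rows are independent given $(A,Y,z)$, so it is enough to gain a factor $1-K^{-O(1)}$, on average, from each row.

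Suppose that $(\Theta_0)_{ij}\neq(\Theta_0)_{i'j}$ for some $1\leq i,i'\leq k$ and $j\notin\{0,i,i'\}$. Then exchanging the entries $i$ and $i'$ often changes the row term, and we gain this factor. Otherwise, after we subtract a linear combination of entries of $s(A,Y,z)$, the row term is $\sum_{i\leq k}\phi_i(r_{ai})$ for some functions $\phi_i\colon\A\to R$. An exchange again gains the factor, unless all the $\phi_i$ agree with one function $\phi$, up to constants, on the support of $\xi$.

If $\phi(\xi)+\Tr(\lambda\xi)$ is constant for some $\lambda\in\A$, then what is left of the phase is a function of $\one^*z$. If not, Fourier inversion gives
\[\E\Big|\E\Big(e\big(\textstyle\sum_i\phi(r_{ai})\big)\Bigm|z_a\Big)\Big|\leq\displaystyle\sum_{\lambda\in\A}\big|\E\,e(\phi(\xi)+\Tr\lambda\xi)\big|^k\leq\tfrac12.\qedhere\]
\end{proof}

\begin{corollary}\label{cor:equi}\leavevmode
\begin{enumerate}
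\item Given $s^0(A,X)$, the other entries of $s(A,X)$ are uniform up to negligible error. If $A$ and $X$ are uniform, then $s(A,X)$ is uniform with negligible relative error at each value.
\item With probability $1-O(\exp(-b^{1/3}))$, the pair $(A,X)$ is generic. The same holds for $(A,X,e_I)$ when $|I|=O(b^{1/10})$.
\item Given $s(A,Y,z)$, the statistic $s(A,X)$ is independent of $(A,Y,z)$ up to negligible error.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (1) and (3) follow from Lemma~\ref{lem:char} by Fourier inversion. For the last claim in (1), the mean of a nontrivial character of $s^0$ is either zero or at most $3^{-b/2}$ in modulus, as it is a product of Gauss sums.

For (2), fix a residue field $\A/\mm=\F_p$ and $\lambda\in\F_{p^2}$. Expose $A-\lambda$ one vertex at a time. The corank rises by at most $1$ at each step. It falls if the new column and the new row lie outside the old column space and row space. By Odlyzko's lemma, the corank stays at most $b/4$ except with probability $2b(1-K^{-2})^{b/4-1}$. A union bound over $\mm$ and $\lambda$ shows that $A$ is regular, even with $b/2$ in place of $b/3$.

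Next fix a nontrivial linear combination $y$, modulo $\mm$, of the columns of $X_+$, $AX_+$ and $A^2X_+$. We may assume that it is not just a multiple of $\one$. Adjoin two more random columns $x,x'$, and take $\mu\neq0$ with $\mu\mm=0$. Given $(A,X)$, the mean of $e(\Tr\mu(x-x')^*y)$ is nonnegative, and it is $1$ when $y\equiv0$. So Lemma~\ref{lem:char}(1) gives $\Prob(y\equiv0)\leq e^{-\sqrt b}$. A union bound shows that $(A,X)$ is generic.

Finally, write
\begin{equation}\label{eq:block}
A=\begin{pmatrix}A'&V\\V^*&B\end{pmatrix},\qquad X=\begin{pmatrix}X'\\X_I\end{pmatrix},
\end{equation}
where the second block is indexed by $I$. A linear relation for $(A,X,e_I)$ restricts to one for $(A',X',V)$. Looking at the highest power of $A$ first, we see that the restriction is nontrivial unless the relation involves only the $e_a$. So $(A,X,e_I)$ has the required independence whenever $(A',X',V)$ does.
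\end{proof}

\section{Obtaining the entropy bound II: The deficiency}\label{sec:II}

Let $g$ be uniform in $O_b$ and independent of everything else. We write $\wt A=gAg^*$ and $\wt Z=gZ$, always with the same $g$.

\begin{definition}
Let $Z$ be a random $\ell$-tuple, and let $\calY$ be a random variable that determines $s(A,Z)$. The \emph{deficiency} of $Z$ given $\calY$ is
\[\df(Z;\calY)=\log\frac{|\Herm_b|\,|\A|^{b\ell}}{|\calS_\ell|}-H(\wt A,\wt Z\mid\calY).\]
We put $\df(Z_1\mid Z_0;\calY)=\df(Z_0,Z_1;\calY)-\df(Z_0;\calY)$, and
\[D(b,\ell)=\df\big(x_1,\dots,x_\ell;\ s(A,X)\big).\]
\end{definition}

By Corollary~\ref{cor:equi}(1), up to negligible error $\df(Z;\calY)$ is the average relative entropy of $(\wt A,\wt Z)$, given $\calY$, with respect to the uniform law on its fiber of $s$. In particular it is at least $-\negl$.

The conditional deficiency is a constant minus $H(\wt Z_1\mid\wt A,\wt Z_0,\calY)$. So both kinds of deficiency can only increase when $\calY$ is enlarged. Also, $\df(Z;\calY)$ is unchanged by an invertible linear change of $Z$ that is determined by $\calY$.

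\begin{lemma}\label{lem:super}
Suppose that $(A,Z_0)$ is generic outside an event of negligible probability, and that $\calY$ determines $s(A,Z_0,Z_1,Z_2)$. With all deficiencies taken given $\calY$, we have $\df(Z_1\mid Z_0)\geq-\negl$ and
\begin{equation}\label{eq:super}
\df(Z_1\mid Z_0)+\df(Z_2\mid Z_0)\leq(1+\eps)\df(Z_1,Z_2\mid Z_0)+\negl.
\end{equation}
Equivalently,
\begin{equation}\label{eq:cond}
\df(Z_1\mid Z_0)\leq\df(Z_1\mid Z_0,Z_2)+\eps\df(Z_1,Z_2\mid Z_0)+\negl.
\end{equation}
\end{lemma}

\begin{proof}
Condition on $\calY$ and on a generic value of $(\wt A,\wt Z_0)$. For $i=1,2$, let $\Omega_i$ be the set of tuples having the prescribed value of $s(\wt A,\wt Z_0,\wt Z_i)$, with its uniform probability measure. By Lemma~\ref{lem:gauss}, up to negligible error, $\df(Z_i\mid Z_0)$ is the average relative entropy of $\wt Z_i$ with respect to $\Omega_i$. This proves the first claim.

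The pair $(\wt Z_1,\wt Z_2)$ also has prescribed cross entries $\wt Z_1^*\wt A^j\wt Z_2$. Let $\kappa$ be the indicator of these constraints on $\Omega_1\times\Omega_2$, multiplied by the number of possible values of the cross entries. Up to negligible error, $\df(Z_1,Z_2\mid Z_0)$ is the average relative entropy of the pair with respect to $\kappa$ times the product measure.

The kernel $\kappa-1$ is a sum of at most $\exp(b^{1/4})$ bilinear characters, with coefficients of modulus $1$. By regularity, each of them has $L^2$ operator norm at most $3^{-b/6}$ on the full spaces of tuples. The sets $\Omega_i$ have density at least $\exp(-O(b^{1/4}))$ in those spaces. So, between $\Omega_1$ and $\Omega_2$, the operator with kernel $\kappa-1$ has norm at most $\exp(O(b^{1/4}))\,3^{-b/6}$ from $L^2$ to $L^2$. It has norm at most $\exp(b^{1/4})$ from $L^1$ to $L^\infty$. By the Riesz--Thorin theorem, its norm from $L^{1+\eps}$ to the dual of $L^{1+\eps}$ is at most $\exp(O(b^{1/4})-c\eps b)$, which is negligible. Hence, for $f_1,f_2\geq0$,
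\[\iint\kappa f_1f_2\leq(1+\negl)\|f_1\|_{1+\eps}\|f_2\|_{1+\eps}.\]

Take $f_i=F_i^{1/(1+\eps)}$, where $F_i$ is the density of $\wt Z_i$. Then both norms are $1$. By Jensen's inequality, the relative entropy of the pair is at least $\E\log(f_1f_2)-\log\iint\kappa f_1f_2$. Averaging gives \eqref{eq:super}.
\end{proof}

The next lemma turns coordinate vectors into columns.

\begin{lemma}\label{lem:pivot}
If $|I|=j$ and $j,\ell=O(b^{1/10})$, then
\[\df\big(X,e_I;\ s(A,X,e_I)\big)=D(b-j,\ell+j)+\negl.\]
Consequently $D(b,\ell)\leq D(b-j,\ell+j)+\negl$.
\end{lemma}

\begin{proof}
Use the notation of \eqref{eq:block}, and call $(B,X_I)$ the \emph{corner}. Block multiplication shows that $s(A,X,e_I)$ carries the same information as the corner together with $s'$. Here $s'$ consists of all entries of $s(A',X',V)$ except those of
\begin{equation}\label{eq:omitted}
V^*A'V,\qquad V^*A'^2V,\qquad V^*A'^2X'_+.
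\end{equation}

Relative entropy between two $O_b$-invariant laws can be computed on orbits. Consider the fiber of $s$ through $(A,X,e_I)$. For all but a negligible fraction of its points, the last $j$ vectors and $\one$ are independent. By Witt's theorem, an element of $O_b$ then moves those $j$ vectors to $e_I$. The stabilizer of $e_I$ is $O_{b-j}$. So the $O_b$-orbits in this part of the fiber correspond to the $O_{b-j}$-orbits of triples $(A',X',V)$ in the fiber of $s'$, and the uniform laws correspond.

The corner is independent of $(A',X',V)$. Therefore, up to negligible error, the left side of the lemma is the relative entropy of the orbit of $(A',X',V)$, given $s'$, with respect to the uniform model. The right side is the same quantity given $s(A',X',V)$. By the chain rule, their difference is the relative entropy of the entries \eqref{eq:omitted} given $s'$. This is negligible by Corollary~\ref{cor:equi}(1).

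For the last claim, enlarge $s(A,X)$ to $s(A,X,e_I)$, and then adjoin $e_I$ using the first part of Lemma~\ref{lem:super}.
\end{proof}

\section{Obtaining the entropy bound III: The recursion}\label{sec:III}

\begin{proposition}\label{prop:main}
If $2h\leq\ell\leq b^{1/10}$, then
\[D(b,\ell)-D(b,\ell-k)\leq\frac{k-\frac12}{h}\big(D(b-h,\ell+h)-D(b,\ell)\big)+\negl.\]
\end{proposition}

\begin{proof}
Write $\Delta_1=D(b,\ell)-D(b,\ell-k)$ and $\Delta_2=D(b-h,\ell+h)-D(b,\ell)$. We omit negligible errors throughout, so that both are nonnegative. Put
\[Z_0=(x_1+x_2,x_3,\dots,x_\ell),\qquad\gamma=\df\big(x_1\mid Z_0;\ s(A,X)\big).\]
By exchangeability, any other pair of columns gives the same $\gamma$.

\emph{Step 1: $k$ columns cost about $(k-1)\gamma$.}
Each coordinate of $z=x_1+\dots+x_k$ is within $m^2(1-K^{-O(1)})^k$ of uniform. So $z$ is uniform and independent of $(A,Y)$. By Corollary~\ref{cor:equi}(3), and then by Lemma~\ref{lem:gauss},
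\[\df\big(Y,z;\ s(A,X)\big)=\df\big(Y,z;\ s(A,Y,z)\big)=D(b,\ell-k).\]
Put $z_j=x_1+\dots+x_j$. With all deficiencies taken given $s(A,X)$, it follows that
\[\Delta_1=\df(z_1,\dots,z_{k-1}\mid z_k,Y)=\sum_{j<k}\df(z_j\mid z_{j+1},\dots,z_k,Y).\]
Knowing all the $z_i$ other than $z_j$ is the same as knowing $x_j+x_{j+1}$ and the other $x_i$. So \eqref{eq:cond} bounds each term by $\gamma+\eps\Delta_1$, and
\begin{equation}\label{eq:step1}
\Delta_1\leq(k-1)\gamma+k\eps\Delta_1.
\end{equation}

\emph{Step 2: exchanging entries.}
Fix $I\subset[b]$ with $|I|=h$. For each $j\leq h-k$, choose independently a uniformly random subset $I_j\subset I$, and put
\[w_j=\sum_{a\in I_j}(x_{2j}-x_{2j-1})_a\,e_a.\]
Let $\calY$ consist of $s(A,X,e_I)$ and the sets $I_j$. It determines the coefficients of the $w_j$. These coefficients are independent, and each is often zero and often nonzero in every residue field. By Odlyzko's lemma, $w_1,\dots,w_{h-k}$ are independent vectors outside an event of negligible probability. They then extend to a basis of the span of $e_I$.

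Replacing $(x_1,x_2)$ by $(x_1+w_1,x_2-w_1)$ exchanges some entries. It preserves the law of $(A,X)$, and it fixes $Z_0$. The new value of $s(A,X)$ is determined by $\calY$. Hence, by \eqref{eq:cond},
\begin{equation}\label{eq:step2}
\gamma\leq\df(x_1+w_1\mid Z_0;\calY)\leq\df(w_1\mid X;\calY)+\eps\df(x_1,w_1\mid Z_0;\calY).
\end{equation}
By Lemmas~\ref{lem:super} and~\ref{lem:pivot}, we have $\df(X,w_1;\calY)\leq D(b-h,\ell+h)$ and $\df(Z_0;\calY)\geq D(b,\ell-k)$. So the last term of \eqref{eq:step2} is at most $\eps(\Delta_1+\Delta_2)$. The same argument applies to each $w_j$.

\emph{Step 3: averaging.}
Repeated use of \eqref{eq:super}, followed by Lemma~\ref{lem:pivot}, gives
\[\sum_{j\leq h-k}\df(w_j\mid X;\calY)\leq(1+\eps)^h\df(e_I\mid X;\calY)\leq(1+\eps)^h\Delta_2.\]
Therefore
\[\gamma\leq\frac{(1+\eps)^h}{h-k}\,\Delta_2+\eps(\Delta_1+\Delta_2).\]
Insert this in \eqref{eq:step1}. We have $(k-1)/(h-k)\leq(k-\frac45)/h$ and $kh\eps=O(b^{-0.47})$, so the proposition follows.
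\end{proof}

\begin{theorem}\label{thm:bounded}
We have $D(b,\ell)\leq K^{O(1)}$ for all $\ell\leq b^{1/20}$.
\end{theorem}

\begin{proof}
Let $b_0=2K^{C_0}$. We prove, for all $b\geq1$ and $\ell\leq b$, that
\[D(b,\ell)\leq4b_0^3-\frac1b+E(b,\ell),\qquad\text{where }E(b,\ell)=b^{-3}\exp(\ell b^{-1/20}).\]
We use induction on $b$ and, for fixed $b$, on $\ell$. The trivial bound $D(b,\ell)\leq3b^2\log m$ settles the cases $b<b_0$ and $\ell>b^{1/10}$.

If $\ell<2h$, use $D(b,\ell)\leq D(b-1,\ell+1)+\negl$. Passing from $b$ to $b-1$ lowers the term $-1/b$ by at least $b^{-2}$. This outweighs both the error and $E(b-1,\ell+1)=O(b^{-3})$.

In the remaining case, put $\lambda=(k-\frac12)/h$ and $\beta=b^{-1/20}$. Proposition~\ref{prop:main} says that
\[D(b,\ell)\leq\frac{D(b,\ell-k)+\lambda D(b-h,\ell+h)}{1+\lambda}+\negl.\]
We have $E(b-h,\ell+h)=e^{\beta h}(1+O(b^{-0.9}))E(b,\ell)$. Also $\lambda h-k=-\frac12$ and $\beta kh=O(b^{-1/50})$. So the same weighted average of $E$ equals
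\[E(b,\ell)\Big(1-\frac{\beta}{2(1+\lambda)}+O(\beta^2kh)\Big)\leq E(b,\ell)-\frac{\beta}{3b^3}.\]
The last term absorbs the negligible error, and the induction is complete.
\end{proof}

\section{Comparison to uniform random matrices}\label{sec:compare}

Let $A_b$ be the leading $b\times b$ block of $M_n$. An \emph{ideal column} is a random vector $x$ that is uniform given $(x^*x,\one^*x)$, where this pair has the same law as for a true column. The \emph{ideal step} borders a matrix with an independent ideal column and a true diagonal entry. It then conjugates the result by a uniform element of $O_{b+1}$.

\begin{lemma}\label{lem:ideal}
The relative entropy of $\wt A_b$ with respect to the uniform law is at most $K^{O(1)}$. The law of $\wt A_{b+1}$ is within $K^{O(1)}b^{-1/40}$ of the law obtained from $\wt A_b$ by an ideal step.
\end{lemma}

\begin{proof}
Take $\ell=\lfloor b^{1/20}\rfloor$. Consider the law under which $s^0(A,X)$ has its true distribution and $(A,X)$ is uniform given $s^0(A,X)$. Under this law, the columns are independent ideal columns, independent of $A$. By Corollary~\ref{cor:equi}(1) and the chain rule, the relative entropy of $(\wt A,\wt X)$ with respect to it is $D(b,\ell)+\negl\leq K^{O(1)}$. The first claim follows, because $\sigma(A)$ takes at most $m^3$ values.

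Relative entropy with respect to a product measure is superadditive. So the relative entropy of $\wt x_1$, given $\wt A$, with respect to an ideal column is at most $K^{O(1)}/\ell$. Pinsker's inequality gives the second claim.
\end{proof}

We next show that ideal steps forget everything except $\sigma$. Equip the $O_b$-invariant functions on $\Herm_b$ with the $L^2$ norm of the uniform probability measure. Let $T$ be the contraction that regards such a function as a function on $\Herm_{b+1}$ and then averages it over $O_{b+1}$. We identify a character $\chi=e(\alpha\tr A+\theta\tr A^2+\varphi\one^*A\one)$ of $\sigma$ with the operator of multiplication by it, in every dimension.

\begin{lemma}\label{lem:mix}\leavevmode
\begin{enumerate}
\item If $r\leq b^{1/10}$ and $F$ has mean $0$, then $\|T^rF\|_2\leq2\cdot3^{-r/2}\|F\|_2$.
\item If $\theta\neq0$, or if $\theta=\varphi=0$ and $\alpha\neq0$, then $\|T\chi T\|\leq\exp(-b^{1/3})$.
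\end{enumerate}
\end{lemma}

\begin{proof}
As a function on $\Herm_{b+r}$, the function $F$ has Fourier transform supported on matrices whose last $r$ columns vanish. The operator $T^r$ averages this transform over $O_{b+r}$-orbits. By Cauchy--Schwarz, on the orbit of $\Theta$ it multiplies the squared norm by at most
\[\Prob(\Theta v_1=\dots=\Theta v_r=0),\]
where $(v_1,\dots,v_r)$ is the image of the last $r$ coordinate vectors under a uniform element of $O_{b+r}$. By Witt's theorem, this is a uniform orthonormal tuple, independent of $\one$, with $\one^*v_i=1$.

(1) If $\Theta\neq0$, the event forces the $v_i$ to satisfy a fixed nontrivial linear equation over some residue field $\F_p$. If the equation is a multiple of $\one^*v=0$, the probability is $0$. Otherwise it is at most $(1+\negl)p^{-r}$, by Lemma~\ref{lem:gauss}.

(2) Call $\Theta$ \emph{small} if its column module can be generated by at most $\sqrt b$ elements. Let $\Pi$ be the projection onto the small frequencies. It commutes with $T$. If $\Theta$ is not small, its kernel has index at least $3^{\sqrt b}$, so $\Prob(\Theta v_1=0)\leq2m^33^{-\sqrt b}$. This bounds $\|T(1-\Pi)\|^2$, and it remains to bound $\Pi\chi\Pi$.

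If $\theta=\varphi=0$, then $\chi$ translates frequencies by the nonzero scalar matrix $\alpha$, so $\Pi\chi\Pi=0$. If $\theta\neq0$, then every Fourier coefficient of $\chi$ is a product of Gauss sums and has modulus at most $3^{-b(b-1)/4}$. There are only $m^{O(b^{3/2})}$ small frequencies, so $\|\Pi\chi\Pi\|\leq e^{-b}$.
\end{proof}

\begin{proposition}\label{prop:sigma}
In models \textup{(I)} and \textup{(II)}, given $\sigma(A_n)$, the matrix $\wt A_n$ is within $K^{O(1)}n^{-1/80}$ of uniform on its fiber of $\sigma$.
\end{proposition}

\begin{proof}
Expand the density of an ideal column in characters of $(x^*x,\one^*x)$. The coefficient of $e(2\theta x^*x+\Tr\varphi\one^*x)$ is negligible unless $2\theta\xi\bar\xi+\Tr\varphi\xi$ is constant. In model (I) this condition forces $\theta=\varphi=0$, since the two components of $\xi$ are independent. In model (II) it forces $\varphi=0$ whenever $\theta=0$. Let $\calX$ be the group of characters $(\alpha,\theta,\varphi)$ of $\sigma$ that satisfy the condition.

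Bordering by a column $x$ and a diagonal entry $a$ adds $(a,\ a^2+2x^*x,\ a+\Tr\one^*x)$ to $\sigma$. So, up to a negligible error in the $L^1$ operator norm, the ideal step acts on densities by
\[\sum_{\chi\in\calX}c_b(\chi)\,\chi T\chi^{-1},\qquad|c_b(\chi)|\leq1.\]

Let $r=\lfloor n^{1/80}\rfloor$. By Lemma~\ref{lem:ideal}, we may replace the last $r$ steps by ideal steps, at a cost of $K^{O(1)}rn^{-1/40}$. Let $F$ be the density of $\wt A_{n-r}$, changed to $0$ wherever it exceeds $3^{r/4}$. By the relative entropy bound, this change removes mass at most $K^{O(1)}/r$. Also $\|F\|_2\leq3^{r/8}$.

Expand the product of the $r$ operators into at most $m^{3r}$ terms. By Lemma~\ref{lem:mix}(2), the terms in which two consecutive characters differ contribute negligibly. For the other terms, Lemma~\ref{lem:mix}(1) shows that $\chi T^r\chi^{-1}F$ is within $2\cdot3^{-3r/8}$ of a multiple of $\chi$. So the density of $\wt A_n$ is within $K^{O(1)}n^{-1/80}$, in $L^1$, of a function of $\sigma$. This is the claim.
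\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ} in models \textup{(I)} and \textup{(II)}]
Let $A$ be regular and let $g$ be a uniform unitary matrix. Then $\one^*gAg^*\one$ is uniform with negligible relative error, by Witt's theorem and Lemma~\ref{lem:gauss}. So for a uniform Hermitian matrix with given $\tr A$ and $\tr A^2$, conditioning also on $\one^*A\one$ changes the law of the unitary conjugacy class negligibly. Now apply Proposition~\ref{prop:sigma}.
\end{proof}

\section{The Laplacian}\label{sec:lap}

Let $L$ be the Laplacian of $G(n,q)$ modulo $m$, so that $\A=R$. In this section $k=\lfloor n^{1/100}\rfloor$ and $h=5k^2$. For $k\leq t\leq2000h$, put $b=n-t$, and let $A$ be the leading $b\times b$ block of $L$. Let $\widehat X$ consist of the last $t$ columns of $L$, restricted to the first $b$ rows. Let $X$ be the first $t-1$ of these columns, and let $Y$ be the first $t-k$.

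The edges to the last $k$ vertices randomize the diagonal of $A$. So, up to negligible error, $(A,Y)$ is distributed as in model (II) with uniform diagonal. It remains to control the last columns. If $\rho$ is the sum of the columns of $\widehat X$, they are tied to $A$ by the relation $A\one=-\rho$. Put
\[D_L(t)=\df\big(X;\ s(A,X)\big).\]

\begin{lemma}\label{lem:lap}
The following hold up to negligible error.
\begin{enumerate}
\item The entries of $X^tAX$, $X^tA^2X$ and $X^tA^2\one$ are uniform given the other entries of $s(A,X)$.
\item Given $s(A,Y)$, the statistic $s(A,X)$ is independent of $(A,Y)$.
\item The pair $(A,X)$ is generic. If $|I|=h$ and $t\leq1999h$, then $(A,X,e_I)$ is generic, and $\df(X,e_I;\ s(A,X,e_I))=D_L(t+h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use $A\one=-\rho$ to write the phase of a character of $s(A,X)$ as in Lemma~\ref{lem:char}, now with $W_0=\widehat X_+\Theta_0\widehat X_+^t$ and $W_j=\widehat X\Theta_j\widehat X^t$ for $j=1,2$. The last row of $\Theta_2$ and the last diagonal entry of $\Theta_1$ are zero. The character involves an entry listed in (1) exactly when $(\Theta_1,\Theta_2)\neq0$.

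The entries of $\widehat X$ and the edges inside $[b]$ are all independent. Adding the edge $ac$ subtracts $d_{ac}d_{ac}^t$ from $A$, where $d_{ac}=e_a-e_c$. So the phase again splits over disjoint triples $(a,c,a')$. The mixed difference in the two edges of a triple is
\[2\big(d_{ac}^tW_2d_{a'c}+\theta\big).\]
If $W_2=0$ and $\theta=0$, the difference in the edge $ac$ is $-d_{ac}^tW_1d_{ac}-2\alpha$.

(1) Let $r_a$ be row $a$ of $\widehat X$. Then $d_{ac}^tW_jd_{a'c}=(r_a-r_c)\Theta_j(r_{a'}-r_c)^t$. If $(\Theta_2,\theta)\neq0$, the mixed difference is often nonzero. If $\Theta_2=0$, $\theta=0$ and $\Theta_1\neq0$, the single difference is often nonzero. So the proof of Lemma~\ref{lem:char}(1) applies.

(2) Let $z$ be the sum of the last $k$ columns of $\widehat X$, and follow the proof of Lemma~\ref{lem:char}(2). Exchanging entries within rows does not change $A$. Suppose that row $a$ is exchanged and rows $c$ and $a'$ are not. For the differenced matrices $W_j$ we then have
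\begin{align*}
d_{ac}^tW_2d_{a'c}&=-w_a(r_{a'}-r_c)\Theta_2u,\\
d_{ac}^tW_1d_{ac}&=-2w_a(r_a-r_c)\Theta_1u-w_a^2u^t\Theta_1u.
\end{align*}
The first is often nonzero if $\Theta_2u\neq0$, and the second is often nonzero if $\Theta_1u\neq0$. The treatment of $\Theta_0$ is unchanged. So every character without cancellation is a function of $s(A,Y,z)$. Because of the zero entries of $\Theta_1$ and $\Theta_2$, it involves none of $z^tAz$, $z^tA^2z$ and $z^tA^2Y$. Now $z$ is $-A\one$ minus the sum of the columns of $Y$. Hence the entries $z^tz$, $z^tY_+$ and $z^tAY$ that can occur are determined by $s(A,Y)$.

(3) Regularity of $A$ is inherited from model (II). A nontrivial relation for $(A,X)$ can be rewritten as $A^2\widehat Xu_2+A\widehat Xu_1+\widehat X_+u_0\equiv0$, where the $u_j$ are not all zero. If $u_1=u_2=0$, this is exponentially unlikely because the rows are independent. Otherwise we argue as in Corollary~\ref{cor:equi}(2). The estimate in (1) is unaffected by adjoining two auxiliary random columns that are not part of the graph. The passage to $(A,X,e_I)$ is as before.

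The proof of Lemma~\ref{lem:pivot} now applies. The entries \eqref{eq:omitted} are uniform given $s'$, by (1). The corner depends on $(A',X',V)$ only through $\one^tV$, which is part of $s'$.
\end{proof}

\begin{lemma}\label{lem:last}
For $t=k$ we have $\df(X\mid\emptyset;\ s(A,X))\leq K^{O(1)}k^{-1/2}$.
\end{lemma}

\begin{proof}
First let $t\leq1999h$ be arbitrary, and omit negligible errors. Let $\gamma$ be the conditional deficiency of one column $x$ of $X$ given the others and $s(A,X)$. Fix $I$ with $|I|=h$. The column $x$ differs from the last column of $\widehat X$ in at least $h/(2K)$ rows of $I$. Exchanging these two columns on a uniformly random subset of $I$ preserves the law of $(A,X)$. It adds a vector $w$ to $x$ and fixes the other columns of $X$.

Choose $\lceil k^{3/2}\rceil$ such subsets independently. By Odlyzko's lemma, the resulting vectors $w$ are independent. Steps 2 and 3 of the proof of Proposition~\ref{prop:main}, with Lemma~\ref{lem:lap}(3), give
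\[\gamma\leq\big((1+\eps)^hk^{-3/2}+\eps\big)D_L(t+h).\]
Apply \eqref{eq:cond} to each of the $k-1$ columns of $X$ outside $Y$. This gives
\begin{equation}\label{eq:laprec}
D_L(t)-\df\big(Y;\ s(A,X)\big)\leq2k^{-1/2}D_L(t+h).
\end{equation}

By Lemma~\ref{lem:lap}(2) and Theorem~\ref{thm:bounded}, we have $\df(Y;\ s(A,X))=D(b,t-k)\leq K^{O(1)}$. Iterate \eqref{eq:laprec} a thousand times, and then use the trivial bound $D_L\leq n^3$. We get $D_L(k+h)\leq K^{O(1)}$. The lemma is now the case $t=k$ of \eqref{eq:laprec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ} in model \textup{(III)}]
Take $t=k$, and let ``close'' mean within $K^{O(1)}n^{-1/400}$. By Proposition~\ref{prop:sigma} and Lemma~\ref{lem:lap}(2), given $s(A,X)$, the matrix $\wt A$ is close to uniform on its fiber of $s(A,\emptyset)$. By Lemma~\ref{lem:last} and Pinsker's inequality, given $\wt A$ and $s(A,X)$, the tuple $\wt X$ is close to uniform among the tuples with these statistics. By Lemma~\ref{lem:gauss}, it follows that $(\wt A,\wt X)$ is close to uniform on its fiber of $s$.

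Let $\Lambda$ be the leading $(n-1)\times(n-1)$ block of $L$, and let $I=\{n-k+1,\dots,n-1\}$. By Lemma~\ref{lem:lap}(1) and the correspondence of orbits in the proof of Lemma~\ref{lem:pivot}, the pair $(\wt\Lambda,\wt e_I)$ is close to uniform on its fiber of $s$. Using Lemma~\ref{lem:gauss} again, we see that $\wt\Lambda$ is close to uniform given $s(\Lambda,\emptyset)$.

The map $\Lambda\mapsto L$ is a bijection onto the symmetric matrices with zero row sums, and it commutes with the action of $O_{n-1}\subset O_n$. Under it, $s(\Lambda,\emptyset)$ carries the same information as
\[\big(\tr L,\ \tr L^2,\ e_n^tLe_n,\ e_n^tL^2e_n\big).\]
All but a fraction $O(\exp(-b^{1/3}))$ of these matrices $L$ are regular, because $P(L)$ and $P(\Lambda)$ have ranks differing by $O(1)$ when $\deg P\leq2$. For regular $L$, conjugating by a uniform element of $O_n$ makes the last two statistics uniform with negligible relative error, by Witt's theorem and Lemma~\ref{lem:gauss}. So conditioning on them changes the law of the $O_n$-orbit negligibly.
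\end{proof}

\section{From conjugacy classes to Galois groups}\label{sec:galois}

Let $N=n$ in models (I) and (II), and let $N=n-1$ in model (III). For a matrix $U$, let $f_U$ be its characteristic polynomial, divided by $x$ in model (III).

\begin{lemma}\label{lem:type}
Let $p$ be an odd prime, which in model \textup{(III)} does not divide $n$. Let $U$ be uniform over $\F_p$ in the relevant space of matrices, conditioned on any values of $\tr U$ and $\tr U^2$. Then $U$ can be coupled with a uniform $\pi\in S_N$ so that, with probability at least $1-3/p-o(1)$, the polynomial $f_U$ is squarefree and the degrees of its irreducible factors are the cycle lengths of $\pi$. The term $o(1)$ is uniform in $p$ and in the two values.
\end{lemma}

\begin{proof}
First drop the conditioning. We claim that every squarefree monic $f$ of degree $N$ has probability at least $(1-2/p)p^{-N}$. Put $E=\F_p[x]/(f)$. In model (I), there are $|\GL_N(\F_p)|/|E^\times|$ matrices with polynomial $f$, and the claim follows.

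In the other two models, $U$ is a uniform self-adjoint operator on a nondegenerate quadratic space of dimension $N$, namely $\F_p^n$ or $\one^\perp$. Suppose that $f$ has $j$ irreducible factors. The nondegenerate symmetric forms on $E$ that make $x$ self-adjoint fall into $|E^\times/E^{\times2}|=2^j$ classes. Each class has $2^j$ automorphisms, and half of the classes have the required discriminant. So the number of operators with polynomial $f$ is half the order of the orthogonal group. This is at least $(1-2/p)p^{N(N-1)/2}$, which proves the claim.

Now $\tr U$ and $\tr U^2$ are the first two power sums of the roots of $f_U$. By Gauss sums, they are uniform with relative error $o(1)$. The power sums are also uniform, with relative error $o(1)$, among the squarefree polynomials of any factorization type that has a part $d\geq\sqrt N$. To see this, fix all the factors except one of degree $d$. For $(\alpha,\theta)\neq0$ we have
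\[\Big|\sum_{y\in\F_{p^d}}\exp\Big(\frac{2\pi i}{p}\Tr_{\F_{p^d}/\F_p}(\alpha y+\theta y^2)\Big)\Big|\leq p^{d/2},\]
and only $O(p^{d/2}+N)$ elements $y$ lie in a proper subfield or are roots of the fixed factors.

So, under the conditioning, each such type $\lambda$ has probability at least $(1-2/p-o(1))a_\lambda$. Here $a_\lambda$ is the proportion of monic polynomials of degree $N$ that are squarefree of type $\lambda$. There are at most $p^d/d$ monic irreducibles of degree $d$, so $a_\lambda$ is at most the probability that $\pi$ has cycle type $\lambda$. Finally, $\sum_\lambda a_\lambda=1-1/p$, and $\pi$ has a cycle of length at least $\sqrt N$ with probability $1-o(1)$. The lemma follows.
\end{proof}

Permutations \emph{invariably generate} $S_N$ if they generate it however each of them is replaced by a conjugate.

\begin{lemma}[\L uczak and Pyber \cite{LP}]\label{lem:LP}
For every $\eta>0$ there is an $r$ such that, for all large $N$, the probability that $r$ independent uniform permutations invariably generate $S_N$ is at least $1-\eta$.
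\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
Fix $\eta>0$, and take $r$ from Lemma~\ref{lem:LP}. Let $m$ be the product of the first $r$ odd primes $p>r/\eta$ modulo which $\xi$ is nonconstant. In model (III) we also require $p\nmid n$. Then Theorem~\ref{thm:univ} applies, with $K$ bounded in models (I) and (II), and with $K\leq(\log n)^{O(r)}$ in model (III). So we can arrange that $f_{M_n}\equiv f_{U_n}\pmod m$ with probability $1-o(1)$.

Given its two traces, the reductions of $U_n$ modulo the primes dividing $m$ are independent, and each is distributed as in Lemma~\ref{lem:type}. Hence, with probability at least $1-4\eta-o(1)$, the polynomial $f_{M_n}$ is squarefree modulo each of these primes, and its $r$ factorization types invariably generate $S_N$. By Dedekind's theorem, its Galois group contains an element of each of these cycle types. So the group is $S_N$, and in particular $f_{M_n}$ is irreducible. Since $\eta$ was arbitrary, the theorem follows.
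\end{proof}

\begin{remark}
The bound in Theorem~\ref{thm:univ} is polynomial in $K$. So the same proof applies to the adjacency matrix and the Laplacian of $G(n,q)$ whenever $n^{-c}\leq q\leq1-n^{-c}$, for a small absolute constant $c>0$.
\end{remark}

\end{document}
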